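# Min-max theory and the volume of free boundary minimal submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equatorial disk has the least volume among free boundary minimal submanifolds of a geodesic ball in a space form, in every dimension and codimension. Using min-max theory, we show that every other embedded free boundary minimal hypersurface of a convex geodesic ball has more than $\sqrt2$ times that volume. If conical singularities are allowed, $\sqrt2$ is the best constant valid in all dimensions.

## 1. Introduction

The two lowest areas of closed minimal surfaces in $S^3$ are $4\pi$ and $2\pi^2$. The first value comes from the monotonicity formula. The second was found by Marques and Neves [14] in their proof of the Willmore conjecture. This paper studies the corresponding two values for the free boundary problem.

Let $M$ be the simply connected $m$-dimensional space form of curvature $K\in\{-1,0,1\}$. Let $B\subset M$ be the open ball with center $o$ and radius $R$, where $R<\pi$ if $K=1$. A *free boundary minimal submanifold* is a compact connected immersed minimal submanifold $\Sigma^k\subset\overline B$ whose boundary is nonempty and lies in $\partial B$, and which meets $\partial B$ orthogonally along $\partial\Sigma$. The simplest example is the *equatorial disk* $D^k$, a totally geodesic $k$-ball through $o$. We write $|\Sigma|$ for volume.

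**1.1. Conjecture** (see [8, 9, 21]). *Every $k$-dimensional free boundary minimal submanifold of a geodesic ball in the hemisphere or in hyperbolic space has volume at least $|D^k|$.*

Our first theorem proves the conjecture, with no restriction on the radius.

**Theorem A.** *Let $\Sigma^k\subset \overline B$ be a free boundary minimal submanifold. Then*
$$|\Sigma|\ge |D^k|,$$
*with equality if and only if $\Sigma$ is an equatorial disk.*

For $K=0$ this is due to Fraser and Schoen [7] when $k=2$, and to Brendle [5] for all $k$. Brendle applies the divergence theorem to a vector field with a pole on $\partial\Sigma$. Freidin and McGrath found suitable vector fields in spherical caps for $k=2$ [8] and for $k=4,6$ [9]. Zhu [21] showed that the $k$-dimensional width of a space form ball is $|D^k|$, and discussed the conjecture from that point of view. We know of no earlier proof for general $k$ and general codimension, for either sign of the curvature.

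Less is known about the next volume. In the Euclidean ball, Barbosa and Viana [4] proved that there is a gap above $|D^k|$, without an explicit value. For surfaces in the Euclidean three-ball, the natural candidate is the critical catenoid (see [12]).

For closed hypersurfaces of $S^{n+1}$, the second volume is $\vartheta_n|S^n|$, where
$$\vartheta_n=\min_{1\le j<n}\frac{\big|S^j(\sqrt{j/n})\times S^{n-j}(\sqrt{(n-j)/n})\big|}{|S^n|}.$$
This is the Solomon–Yau conjecture, proved in [14] for $n=2$ and in a recent preprint of OpenAI [16] for all $n$. The numbers $\vartheta_n$ decrease strictly from $\vartheta_2=\pi/2$ to $\sqrt2$. The bound $\sqrt2$ was obtained earlier by Ilmanen and White [11] for topologically nontrivial area-minimizing cones.

In the next statements, an *embedded free boundary minimal hypersurface* satisfies $\Sigma\cap\partial B=\partial\Sigma$ and may have finitely many interior singular points. If there are any, we require that the regular part be connected, that $\Sigma$ be stationary in $B$, and that each singular point have a tangent cone not contained in a hyperplane.

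**Theorem B.** *Let $m=n+1\geq3$, and assume $R\le\pi/2$ if $K=1$. If $\Sigma^n\subset\overline B$ is an embedded free boundary minimal hypersurface other than an equatorial disk, then*
$$|\Sigma|\ge\vartheta_n|D^n|>\sqrt2\,|D^n|.$$

We deduce it from [16] and the following min-max theorem. A varifold is called *cyclic* if its associated flat chain mod 2 has no boundary.

**Theorem C.** *Under the hypotheses of Theorem B, there is a stationary integral $n$-varifold $W$ in $S^{n+1}$, cyclic if $n\le3$, such that*
$$1<\frac{\|W\|(S^{n+1})}{|S^n|}\le\frac{|\Sigma|}{|D^n|}.$$

Let $\beta_n(B)$ be the infimum of $|\Sigma|/|D^n|$ over the hypersurfaces in Theorem B.

**Corollary D.** *For $n\ge3$ we have $\vartheta_n\le\beta_n(B)\le\vartheta_{n-1}$. Hence, uniformly in $K$ and $R$,*
$$\beta_n(B)=\sqrt2\Big(1+\frac1{4n}+O(n^{-2})\Big).$$

**1.2. Remark.** The constant $\vartheta_n$ is attained when $B$ is a hemisphere, by half of a Clifford hypersurface. For other balls we do not determine $\beta_n(B)$ exactly. Theorems A and C do not depend on the results of [16].

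## 2. Main ideas and organization

**2.1. The method of Marques and Neves.** In [14], a surface is placed in a canonical family whose areas are controlled by a Heintze–Karcher inequality [10, 17]. On the boundary of the parameter space the family degenerates to round spheres. A nonzero degree there forces min-max theory to produce a minimal surface larger than the equator. We follow this scheme.

**2.2. Canonical family.** We view $M$ as the time-zero slice of Minkowski, de Sitter or anti-de Sitter space, and follow the null lines normal to $\Sigma$. Before these lines focus, minimality prevents the area element of a cross-section from increasing. This principle is familiar in relativity (see [19]).

The use of Lorentz boosts of the distance function, in place of the conformal maps of [14], comes from [16]. We add two observations:

- The free boundary condition keeps the lines issuing from $\partial\Sigma$ out of the relevant region of spacetime.
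- That region contains conical slices which contract onto $B$ for every sign of $K$.

**2.3. Boundary blow-up.** As the boost tends to infinity, the cross-sections converge to cones over round spheres, each oriented cone occurring once. The equatorial disks are among these cones, so Theorem A for embedded hypersurfaces can be read from the boundary of the family.

In this limit, $\Sigma$ is being compared with the union of the null lines normal to an equatorial disk. That comparison makes sense in any codimension. It gives a volume-nonincreasing map from part of the unit normal bundle of $\Sigma$ onto almost all of the unit normal bundle of $D^k$. This proves Theorem A without any min-max step. The use of a contact set is in the spirit of [3, 6].

**2.4. Min-max.** We move the family to a hemisphere by a radial map, as is done for waist inequalities in [1, 21]. We approximate the hemisphere by closed manifolds and apply min-max theory there. Reflecting the limit gives the varifold of Theorem C.

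**2.5. Organization.** Section 3 contains three lemmas on null lines, and Section 4 proves Theorem A. Sections 5 and 6 construct the canonical family. Sections 7 and 8 estimate the width, and Section 9 proves the remaining results. Two technical statements are proved in Part II. The Appendix extends the theorem of [16] to varifolds.

# Part I. Proof of the volume bounds

## 3. Normal null lines

**3.1. Notation and definitions.** Let $\operatorname{sn}r$ be $\sin r$, $r$ or $\sinh r$ for $K=1,0,-1$, and let $\operatorname{cn}=\operatorname{sn}'$. In polar coordinates $(r,\theta)$ about $o$, set
$$x=\operatorname{sn}(r)\,\theta\in\mathbb R^m,\qquad \varphi=\int_0^r\operatorname{sn}.$$
This identifies $M$ with $\{(x,\varphi):|x|^2+K\varphi^2=2\varphi,\ \varphi\ge0\}$. The metric $g$ is induced by the quadratic form $q(x,\varphi)=|x|^2+K\varphi^2$. We have
$$\nabla^2x=-Kx\,g,\qquad\nabla^2\varphi=(1-K\varphi)g,\qquad q(p-p')>0\ \text{ for distinct }p,p'\in M.\tag{1}$$
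A vector $(a,\alpha)$ is tangent to $M$ at $(x,\varphi)$ exactly when
$$x\cdot a+(K\varphi-1)\alpha=0.\tag{2}$$
Write $B=\{\varphi<\varphi_R\}$ and $x_\omega=x\cdot\omega$. The outward conormal of $\Sigma$ is $\partial_r=\nabla\varphi/\operatorname{sn}R$.

Our spacetime is
$$\mathbf M=\{(y,\psi,\tau)\in\mathbb R^m\times\mathbb R\times\mathbb R:\ |y|^2+K\psi^2-\tau^2=2\psi\},$$
with the Lorentzian metric induced by $Q=q-\tau^2$. If $\nu\in T_pM$ is a unit vector, then by (2) the null line $\tau\mapsto(p+\tau\nu,\tau)$ lies in $\mathbf M$.

To $P=(y,\psi,\tau)\in\mathbf M$ we associate the function on $M$
$$\ell_P(p)=\tfrac12Q\big(P-(p,0)\big)=\psi+(1-K\psi)\varphi-y\cdot x,\qquad p=(x,\varphi).$$

In this section $\Sigma$ is as in Theorem A or Theorem B, and $\Sigma^\circ$ is its set of regular interior points. For a unit normal $\nu$, put $S_\nu X=(\nabla_X\nu)^\top$. Minimality says that $\operatorname{tr}S_\nu=0$.

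**3.2. Lemma.** *Let $P=(y,\psi,\tau)\in\mathbf M$ with $\psi<\varphi_R$ and $\tau\ne0$. Suppose that $\ell_P(p)=0$ for some $p\in\overline B$.*

*(i) There is a unit vector $\nu\in T_pM$ with $P=(p+\tau\nu,\tau)$ and $\nabla\ell_P(p)=-\tau\nu$.*

*(ii) If $p\in\partial B$, then $\partial_r\ell_P(p)>0$.*

*(iii) If $p\in\Sigma$ and $\ell_P\ge0$ on $\Sigma$, then $p\in\Sigma^\circ$, $\nu$ is normal to $\Sigma$, and $I+\tau S_\nu\ge0$.*

*Proof.* Let $\eta=(y-x,\psi-\varphi)$. Substituting $\eta$ in the left side of (2) gives $-\ell_P(p)=0$, so $\eta$ is tangent to $M$. Also $q(\eta)-\tau^2=2\ell_P(p)=0$. For a tangent vector $(a,\alpha)$, (2) gives
$$\langle\eta,(a,\alpha)\rangle=y\cdot a-(1-K\psi)\alpha=-d\ell_P(a,\alpha).$$
This proves (i) with $\nu=\eta/\tau$.

If $p\in\partial B$, then $\langle\nabla\ell_P,\nabla\varphi\rangle=-d\varphi(\eta)=\varphi_R-\psi>0$. This is (ii).

In (iii), $p$ is a minimum point of $\ell_P|_\Sigma$. By (ii) and the free boundary condition, $p\notin\partial\Sigma$. Since $\nabla \ell_P(p)\neq0$, every tangent cone at $p$ lies in a half-space. The link of a stationary cone has zero centroid, so every such cone lies in a hyperplane. Thus $p$ is regular, and $\nu$ is normal to $\Sigma$.

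By (1), $\nabla^2\ell_P=(1-K\ell_P)g$, which equals $g$ at $p$. The Hessian of $\ell_P|_\Sigma$ at $p$ is therefore $I+\tau S_\nu$, and it is nonnegative. ∎

**3.3. Lemma.** *Let $\tau$ be a smooth function on an open subset of the unit normal bundle of $\Sigma^\circ$, and let $P(p,\nu)=(p+\tau\nu,\tau)$. Then*
$$Q(dP)=|(I+\tau S_\nu)dp|^2+\tau^2|\nabla^\perp\nu|^2.\tag{3}$$
*Where $I+\tau S_\nu\ge0$ we have $\det(I+\tau S_\nu)\le1$, with equality only if $\tau S_\nu=0$.*

*Proof.* Differentiate (2) for the vector $\nu$ and use $\langle dp,\nu\rangle=0$. This shows that $d\nu$ is tangent to $M$, so $d\nu=S_\nu dp+\nabla^\perp\nu$. Hence
$$dP=\big((I+\tau S_\nu)dp+\tau\nabla^\perp\nu+\nu\,d\tau,\ d\tau\big).$$
The three spatial terms are orthogonal, and the two terms $d\tau^2$ cancel. The last assertion is the arithmetic–geometric mean inequality. ∎

**3.4. Lemma.** *For each unit vector $\omega\in\mathbb R^m$, the function $x_\omega$ either changes sign on $\Sigma$ or vanishes identically.*

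*Proof.* Let $x_0=1-K\varphi=\operatorname{cn}r$. By (1), $X=x_0\nabla x_\omega-x_\omega\nabla x_0$ is a Killing field. On $\partial B$,
$$\langle X,\partial_r\rangle=\frac{\operatorname{cn}^2R+K\operatorname{sn}^2R}{\operatorname{sn}R}\,x_\omega=\frac{x_\omega}{\operatorname{sn}R}.$$
The first variation formula gives $\int_{\partial\Sigma}x_\omega=0$.

Suppose that $x_\omega$ does not change sign. Then it vanishes on $\partial\Sigma$, and so does its conormal derivative $(\operatorname{cn}R/\operatorname{sn}R)\,x_\omega$. Since $\Delta_\Sigma x_\omega=-kKx_\omega$, the Hopf lemma and the strong maximum principle give $x_\omega\equiv0$. ∎

## 4. Proof of Theorem A

If some $x_\omega$ vanishes on $\Sigma$, we replace $M$ by the totally geodesic hypersurface $\{x_\omega=0\}$, and repeat. If this process reaches $m=k$, then $\Sigma$ is a connected covering of $\overline B$, hence an equatorial disk.

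We may therefore assume that $c=m-k\ge1$ and, by Lemma 3.4, that every $x_\omega$ changes sign on $\Sigma$. We must show that $|\Sigma|>|D^k|$.

Split $\mathbb R^m=\mathbb R^k\oplus\mathbb R^c$, and let $D=\{(z,\psi)\in B:z\in\mathbb R^k\}$. By analyticity, $\Sigma\cap D$ has $k$-dimensional measure zero. The future null rays normal to $D$ form the hypersurface
$$\mathcal L=\{(z+\tau e,\psi,\tau):(z,\psi)\in D,\ e\in S^{c-1},\ \tau>0\}\subset\mathbf M.$$
On $\mathcal L$, the form $Q$ induces the degenerate metric
$$g_D+\tau^2|de|^2.\tag{4}$$

**4.1. First step.** *We construct a map between the unit normal bundles.*

Two points $P,P'$ of $\mathcal L$ satisfy
$$Q(P-P')=q\big((z,\psi)-(z',\psi')\big)+2\tau\tau'(1-e\cdot e').$$
This is positive unless they lie on the same generating ray. By (4), the only null directions tangent to $\mathcal L$ are those of its generators. Each generator starts from a point of $D$. Hence a null line through $(p,0)$, with $p\notin D$, meets $\mathcal L$ at most once, and does so transversally.

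Let $\mathcal O$ be the set of unit normals $(p,\nu)$, with $p\in\Sigma^\circ\setminus D$, whose null line meets $\mathcal L$. It is open, and the equation
$$(p+\tau\nu,\tau)=(z+\tau e,\psi,\tau)$$
defines a smooth function $\tau>0$ and a smooth map
$$G:\mathcal O\to D\times S^{c-1},\qquad G(p,\nu)=((z,\psi),e).$$

Formulas (3) and (4) compute the same quadratic form on $\mathcal O$. Both volume elements contain the factor $\tau^{c-1}$, which cancels. Thus, for the natural metric on the unit normal bundle,
$$\operatorname{Jac}G=|\det(I+\tau S_\nu)|.$$

**4.2. Second step.** *The image of $\mathcal C=\{(p,\nu)\in\mathcal O:I+\tau S_\nu\ge0\}$ contains $(D\setminus\Sigma)\times S^{c-1}$.*

Fix $(z,\psi)\in D\setminus\Sigma$ and $e\in S^{c-1}$. The function $\ell_0=\ell_{(z,\psi,0)}$ is positive on $\Sigma$, and $x_e$ is positive somewhere on $\Sigma$. Define $\tau>0$ by
$$\frac1\tau=\max_\Sigma\frac{x_e}{\ell_0},$$
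and let $p$ be a maximum point. Then $x_e(p)>0$, so $p\notin D$.

For $P=(z+\tau e,\psi,\tau)$ we have $\ell_P=\ell_0-\tau x_e\ge0$ on $\Sigma$, with equality at $p$. Lemma 3.2 provides a unit normal $\nu$ with $(p,\nu)\in\mathcal C$ and $G(p,\nu)=((z,\psi),e)$.

**4.3. Third step.** The area formula and Lemma 3.3 give
$$|D^k|\,|S^{c-1}|\le\int_{\mathcal C}\det(I+\tau S_\nu)\le|\Sigma|\,|S^{c-1}|,$$
where $S^0$ carries counting measure.

If equality held, then $S_\nu=0$ for almost every unit normal, and $\Sigma$ would be totally geodesic. It is tangent to $\partial_r$ along its boundary, so it would lie in a totally geodesic $k$-plane through $o$. This contradicts the assumption that every $x_\omega$ changes sign. ∎

## 5. Canonical family: First properties

From now on $\Sigma$ is as in Theorem B. The complement of finitely many points in $B$ is simply connected, so $B\setminus\Sigma$ has two components $A$ and $A^*$. Let $N$ be the unit normal pointing into $A^*$, and let $S=S_N$.

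Since $\Sigma$ is not an equatorial disk, every $x_\omega$ changes sign on it, and $S\not\equiv0$. By analyticity, the sets $\{x_\omega=0\}$ and $\{S=0\}$ have measure zero in $\Sigma$.

On the region $\mathcal R=\{P\in\mathbf M:0<\psi<\varphi_R\}$ consider the continuous functions
$$f(P)=\min_{\overline A}\ell_P,\qquad f^*(P)=\min_{\overline{A^*}}\ell_P,$$
and the open sets
$$U=\{f^*>0\}\cup\{\tau>0,\ f<0\},\qquad U^*=\{f>0\}\cup\{\tau<0,\ f^*<0\}.$$

**5.1. Lemma.** *The sets $U$ and $U^*$ are disjoint. With finitely many exceptions, every point of $\mathcal R\setminus(U\cup U^*)$ has the form $(p+\tau N(p),\tau)$, where $p\in\Sigma^\circ$ and $I+\tau S(p)\ge0$.*

*Proof.* Let $P\in\mathcal R$ and $\rho=(2\psi-K\psi^2)^{1/2}>0$, so that $|y|^2=\rho^2+\tau^2$. At the point $(\rho y/|y|,\psi)\in B$ we have $\ell_P=\rho(\rho-|y|)\le0$. So $f$ and $f^*$ are not both positive, and disjointness follows.

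Now let $P\notin U\cup U^*$, so that $f(P)\le0$ and $f^*(P)\le0$. If $\tau=0$, then (1) shows that $P=(p,0)$ with $p\in\Sigma\cap B$. The singular points account for the exceptions.

If $\tau>0$, then $f(P)=0$. Let $p\in\overline A$ be a point where $\ell_P=0$. From any point of $\overline A\cap\partial B$ there is a curve in $\overline A$ with initial velocity $-\partial_r$; at points of $\partial\Sigma$ we take it inside $\Sigma$. So $p\notin\partial B$ by Lemma 3.2(ii). Also $p\notin A$, because $\nabla\ell_P(p)\ne0$.

Thus $p\in\Sigma$, and Lemma 3.2(iii) applies. Since $\ell_P\ge0$ on $A$, we have $\nu=N$. If $\tau<0$, the same argument with $A^*$ again gives $\nu=N$. ∎

Write $v\in\mathbb R^{n+1}$ as $v=s\omega$, with $s\ge0$ and $|\omega|=1$. Put $\gamma=\sqrt{1+s^2}$, and let $y^\perp$ be the component of $y$ orthogonal to $\omega$. The boost
$$\Lambda_v(y,\psi,\tau)=\big(y^\perp+(\gamma\,y\cdot\omega+s\tau)\omega,\ \psi,\ s\,y\cdot\omega+\gamma\tau\big)$$
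preserves $Q$ and $\mathcal R$. For $b\in\mathbb R$ define
$$E_{v,b}:B\setminus\{o\}\to\mathcal R,\qquad E_{v,b}(z,\psi)=\Lambda_v\big(\sqrt{1+b^2}\,z,\ \psi,\ b|z|\big).$$

**5.2. Definition.** The *canonical family* of $\Sigma$ is
$$\Gamma_{v,b}=B\cap\partial\Omega_{v,b},\qquad\text{where }\ \Omega_{v,b}=E_{v,b}^{-1}(U),\quad(v,b)\in\mathbb R^{n+1}\times\mathbb R.$$

In particular $\Omega_{0,0}=A\setminus\{o\}$.

**5.3. Theorem.** *For all $(v,b)$,*
$$\mathcal H^n(\Gamma_{v,b})\le(1+b^2)^{-(n-1)/2}\,|\Sigma|.$$
*The same bound holds for $Z_{v,b}=E_{v,b}^{-1}\big(\mathcal R\setminus(U\cup U^*)\big)$.*

*Proof.* Since $\Gamma_{v,b}\subset Z_{v,b}\cup\{o\}$, it suffices to treat $Z_{v,b}$. The map $E=E_{v,b}$ is a spacelike embedding with induced metric
$$g_b=dr^2+(1+b^2)\operatorname{sn}^2(r)\,|d\theta|^2.$$
For distinct points of $B\setminus\{o\}$,
$$Q\big(E(z,\psi)-E(z',\psi')\big)=q\big((z,\psi)-(z',\psi')\big)+b^2\big(|z-z'|^2-(|z|-|z'|)^2\big)>0.$$
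So every null line meets the image of $E$ at most once, and transversally. On an open subset of $\Sigma^\circ$, the equation
$$E(Y(p))=(p+\tau(p)N(p),\tau(p))$$
therefore defines smooth maps $\tau$ and $Y$.

By Lemma 3.3, the Jacobian of $Y$ with respect to $g_b$ is $|\det(I+\tau S)|$. The eigenvalues of $g_b$ relative to $g$ are $1$ and $1+b^2$, the latter with multiplicity $n$. Hence the Jacobian with respect to $g$ satisfies
$$\operatorname{Jac}Y\le(1+b^2)^{-(n-1)/2}\,|\det(I+\tau S)|.\tag{5}$$
By Lemma 5.1, $Y(\{I+\tau S\ge0\})$ contains all but finitely many points of $Z_{v,b}$. The area formula and Lemma 3.3 complete the proof. ∎

## 6. Canonical family: Boundary blow-up

Compactify $\mathbb R^{n+1}$ by adding a point $\infty\omega$ for each $\omega\in S^n$. Let $\mathcal X$ be the product of this closed ball with $[-\infty,\infty]$. It is an $(n+2)$-cell with an involution $\xi\mapsto-\xi$.

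On $\partial\mathcal X$ define
$$\Omega_{\infty\omega,b}=\{(z,\psi)\in B:\sqrt{1+b^2}\,z\cdot\omega+b|z|>0\},\qquad\Omega_{v,-\infty}=\emptyset,\qquad\Omega_{v,+\infty}=B.$$
As before, put $\Gamma_\xi=B\cap\partial\Omega_\xi$.

**6.1. Theorem.** *The family $\{\Omega_\xi\}_{\xi\in\mathcal X}$ has the following properties.*

*(i) It is continuous in $L^1$.*

*(ii) For $\xi\in\partial\mathcal X$, the sets $\Omega_{-\xi}$ and $B\setminus\Omega_\xi$ agree up to measure zero.*

*(iii) $\mathcal H^n(\Gamma_\xi)\le|\Sigma|$ for all $\xi$.*

*(iv) $\displaystyle\lim_{\delta\to0}\ \sup_{\xi\in\mathcal X,\ p\in\overline B}\mathcal H^n(\Gamma_\xi\cap B_\delta(p))=0$.*

*Proof.* Property (ii) is clear from the definition.

At a finite parameter $(v,b)$, the map $E_{v,b}$ sends almost every point into one of the open sets $U,U^*$, by Theorem 5.3. Dominated convergence gives continuity there.

Next let $v_i\to\infty\omega$ and $b_i\to b\in\mathbb R$, with $v_i$ finite. Fix $(z,\psi)$ such that
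$$T=\sqrt{1+b^2}\,z\cdot\omega+b|z|\ne0,$$
and write $P_i=E_{v_i,b_i}(z,\psi)=(y_i,\psi,\tau_i)$. Then
$$\frac{\tau_i}{|v_i|}\to T,\qquad\frac{y_i}{|v_i|}\to T\omega,\qquad\frac{\ell_{P_i}}{|v_i|}\to-Tx_\omega.$$
Because $x_\omega$ changes sign on $\Sigma\subset\overline A\cap\overline{A^*}$, both $f(P_i)$ and $f^*(P_i)$ are eventually negative. So for large $i$ we have $P_i\in U$ if $T>0$, and $P_i\in U^*$ if $T<0$. The family is visibly continuous on $\partial\mathcal X$, so continuity holds whenever $b$ is finite.

The boundary of $\Omega_{\infty\omega,b}$ is a cone over a round sphere, and its measure equals the perimeter of $\Omega_{\infty\omega,b}$ in $B$. By lower semicontinuity of perimeter, it satisfies the bound of Theorem 5.3. This proves (iii).

That bound and the relative isoperimetric inequality show that
$$\min\{\operatorname{vol}\Omega_{v,b},\operatorname{vol}(B\setminus\Omega_{v,b})\}\to0\qquad\text{as }b\to+\infty,$$
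uniformly in $v$. The parameters with $b_0\le b<\infty$ form a connected set. So for large $b_0$, the same one of the two volumes is small throughout that set. Taking $v=\infty\omega$ shows that it is the second. The case $b\to-\infty$ is symmetric, and (i) follows.

Property (iv) is proved in Section 10. ∎

## 7. Min-max family

**7.1. Widths.** For a closed Riemannian $(n+1)$-manifold, let $\mathcal Z_n$ be the space of mod 2 boundaries with the flat topology. The map $\Omega\mapsto\partial\Omega$ is a double cover of $\mathcal Z_n$ by the sets of finite perimeter. It defines a class $\bar\lambda\in H^1(\mathcal Z_n;\mathbb Z_2)$.

A continuous map $\Phi$ from a finite complex to $\mathcal Z_n$ is a *$p$-sweepout* if $\Phi^*\bar\lambda^p\ne0$. The *$p$-width* $\omega_p$ is the infimum of the supremum of the mass, over $p$-sweepouts with no concentration of mass [15]. We use the following form of the Almgren–Pitts theorem, due to Y. Li [13].

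**7.2. Theorem** ([13]). *If $n+1\ge3$, then for every $p$ there is a stationary integral varifold of mass $\omega_p$. Its support is a smooth embedded minimal hypersurface outside a set of dimension at most $n-7$.*

Let $u$ be a coordinate function on the unit sphere $S^{n+1}$, and let $S_+=\{u>0\}$.

**7.3. Lemma.** *Let $\kappa=|S^n|/(2|D^n|)$. There is a bi-Lipschitz map $h$ from $B$ onto $S_+$ that multiplies $n$-dimensional volume by at most $\kappa$.*

*Proof.* Send polar coordinates $(r,\theta)$ to polar coordinates $(\sigma(r),\theta)$, where
$$\int_0^{\sigma(r)}\sin^{n-1}=\kappa\int_0^r\operatorname{sn}^{n-1}.$$
Then $\sigma(R)=\pi/2$. The radial stretch is $\alpha=\sigma'$ and the tangential stretch is $\beta=\sin\sigma/\operatorname{sn}r$. They satisfy $\alpha\beta^{n-1}=\kappa$, so it suffices to prove $\beta\le\alpha$. This is equivalent to $\sin^n\sigma\le\kappa\operatorname{sn}^nr$.

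Both sides vanish at $r=0$. Their derivatives are $n\kappa\operatorname{sn}^{n-1}r\cos\sigma$ and $n\kappa\operatorname{sn}^{n-1}r\operatorname{cn}r$. If $K\le0$, then $\cos\sigma\le1\le\operatorname{cn}r$. If $K=1$, then $R\le\pi/2$ gives $\kappa\ge1$, so $\sigma\ge r$ and again $\cos\sigma\le\operatorname{cn}r$. ∎

Let $\chi(t)=0$ for $t\ge0$ and $\chi(t)=e^{1/t}$ for $t<0$. Define smooth weights and metrics on $S^{n+1}$ by
$$w_j=e^{-j\chi(u)},\qquad \hat g_j=w_j^{2/n}g_{S^{n+1}}.$$
The $n$-volume in $\hat g_j$ is the round $n$-volume weighted by $w_j$. These metrics decrease with $j$, so the limit
$$\mathbf L=\lim_{j\to\infty}\omega_{n+2}(S^{n+1},\hat g_j)$$
exists.

**7.4. Theorem.** $\mathbf L\le\kappa|\Sigma|$.

*Proof.* Fix a small $\varepsilon>0$. Let $F$ be the radial homeomorphism from $S_+$ onto the complement of the south pole that acts on the polar distance by the affine maps
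$$[0,\tfrac\pi2-\varepsilon]\to[0,\tfrac\pi2+\varepsilon],\qquad[\tfrac\pi2-\varepsilon,\tfrac\pi2)\to[\tfrac\pi2+\varepsilon,\pi).$$
The *min-max family* is $\Phi(\xi)=\partial\big[F(h(\Omega_\xi))\big]$.

By Theorem 6.1(i) and (ii), $\Phi$ is continuous and descends to the quotient of $\mathcal X$ by the antipodal map of its boundary. This quotient is $\mathbb{RP}^{n+2}$. The segment $\{v=0\}$ generates its fundamental group, and along it the sets pass from $\emptyset$ to the whole sphere. Thus $\Phi^*\bar\lambda$ generates $H^1(\mathbb{RP}^{n+2};\mathbb Z_2)$, and $\Phi$ is an $(n+2)$-sweepout.

Away from the south pole, mass does not concentrate by Theorem 6.1(iv). The tangential stretch of $F$ tends to zero at $\partial S_+$, and since $n\ge2$, so does its $n$-dimensional Jacobian. Hence mass does not concentrate at the south pole either.

On the first interval, $F$ stretches lengths by at most $L_\varepsilon=(\pi+2\varepsilon)/(\pi-2\varepsilon)$. On the second it is Lipschitz, and $w_j\to0$ uniformly on the image. Therefore $\mathbf L\le L_\varepsilon^n\kappa|\Sigma|$. Let $\varepsilon\to0$. ∎

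## 8. Lower bound on width

**8.1. Theorem.** $2\mathbf L>|S^n|$.

*Proof.* We adapt the centroid argument of [16]. Let $\gamma_n$ be the least perimeter of a subset of $S^{n+1}$ with half the volume and zero centroid. It is attained, by compactness in $BV$. Hemispheres are the only isoperimetric sets of half volume, and their centroids are not zero. So $\gamma_n>|S^n|$.

Let $\Psi$ be any $(n+2)$-sweepout of $(S^{n+1},\hat g_j)$. Let $u_1,\dots,u_{n+1}$ be the coordinates other than $u$. On the double cover $\{(\xi,\Omega):\partial\Omega=\Psi(\xi)\}$ consider the continuous map
$$(\xi,\Omega)\mapsto\int_{S_+}(2\cdot\mathbf 1_\Omega-1)\,(1,u_1,\dots,u_{n+1})\in\mathbb R^{n+2}.$$
It is odd under taking complements. If it had no zero, then $\Psi^*\bar\lambda$ would be pulled back from $\mathbb{RP}^{n+1}$, and its $(n+2)$-th power would vanish.

At a zero, the union of $\Omega\cap S_+$ with its reflection has half the volume and zero centroid. Its perimeter is twice the perimeter of $\Omega$ in $S_+$, where $\hat g_j$ is round. So $2\omega_{n+2}(S^{n+1},\hat g_j)\ge\gamma_n$ for every $j$. ∎

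## 9. Proof of Theorems B and C

The next statement is proved in Section 11.

**9.1. Proposition.** *There is a stationary integral $n$-varifold $W$ in the round sphere $S^{n+1}$, cyclic if $n\le3$, with mass $2\mathbf L$.*

By Theorems 7.4 and 8.1,
$$|S^n|<2\mathbf L\le2\kappa|\Sigma|=|S^n|\,\frac{|\Sigma|}{|D^n|}.$$
This proves Theorem C.

Since its mass exceeds $|S^n|$, the varifold $W$ is not an equator of multiplicity one. Theorem A.2 in the Appendix gives $2\mathbf L\ge\vartheta_n|S^n|$, and Theorem B follows.

For Corollary D, take the cone with vertex $o$ over a Clifford hypersurface of least volume in the unit sphere of $T_oM$. It is minimal, meets $\partial B$ orthogonally, and has volume $\vartheta_{n-1}|D^n|$.

Finally, put $d_j=|S^j|\big(j/(2\pi e)\big)^{j/2}$, so that $\vartheta_n=\min_jd_jd_{n-j}/d_n$. The sequence $d_j$ is log-convex [16, proof of Lemma 2.1], so the minimum occurs at $j=\lfloor n/2\rfloor$. Stirling's formula gives $d_j=\sqrt2\,(1+\frac1{12j}+O(j^{-2}))$, and the expansion follows. ∎

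# Part II. Technical work

## 10. No area concentration

We prove Theorem 6.1(iv). It is clear for the round cones on $\partial\mathcal X$. If it fails, there are finite parameters $(v_i,b_i)$ and balls $B_i$, shrinking to a point $(z_0,\psi_0)\in\overline B$, with
$$\mathcal H^n(\Gamma_{v_i,b_i}\cap B_i)\ge\delta>0.$$
By Theorem 5.3 the $b_i$ are bounded. After passing to a subsequence, $b_i\to b$, and either $v_i\to v\in\mathbb R^{n+1}$ or $v_i\to\infty\omega$.

Let $\tau_i,Y_i$ be the maps from the proof of Theorem 5.3. Put $J_i=\det(I+\tau_iS)$ on the set where $I+\tau_iS\ge0$ and $Y_i\in B_i$, and put $J_i=0$ elsewhere. Then $0\le J_i\le1$, and (5) gives $\int_\Sigma J_i\ge\delta$. We obtain a contradiction by showing that $J_i\to0$ almost everywhere.

Consider a point $p$ with $S(p)\ne0$ and $\limsup J_i(p)>0$. Since $S(p)$ has eigenvalues of both signs, the condition $I+\tau_iS\ge0$ bounds $\tau_i(p)$. Along a subsequence, $\tau_i(p)\to\tau$ with
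$$\det(I+\tau S(p))>0.\tag{6}$$
Write $(p+\tau N(p),\tau)=(y,\psi,\tau)$. We show that the set of such $p$ has measure zero.

*Case 1: $v_i\to v$.* The formula for $E_{v,b}$ extends continuously to $\overline B$, and $(y,\psi,\tau)=E_{v,b}(z_0,\psi_0)$. So $\tau$ equals a constant $\tau_0$, and $p$ lies in a fixed level set of the smooth map $p\mapsto p+\tau_0N(p)$. The differential $I+\tau_0S$ vanishes almost everywhere on that level set. Thus (6) holds only on a null set.

*Case 2: $v_i\to\infty\omega$.* We may discard the null set $\{x_\omega=0\}$. Write $(p+\tau_iN,\tau_i)=(y_i,\psi_i,\tau_i)$. After applying $\Lambda_{v_i}^{-1}$, the time coordinate of this point is
$$\sqrt{1+|v_i|^2}\,\tau_i-v_i\cdot y_i.$$
It is bounded, by the definition of $E_{v_i,b_i}$. The boost does not change $\psi_i$ or the component of $y_i$ orthogonal to $v_i$. In the limit,
$$\tau=y\cdot\omega,\qquad y^\perp=\sqrt{1+b^2}\,z_0^\perp,\qquad\psi=\psi_0.\tag{7}$$

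With $N_\omega=dx_\omega(N)$, the first equation reads $\tau(1-N_\omega)=x_\omega$. Hence $N_\omega(p)\ne1$, and $\tau$ is the value at $p$ of the smooth function $\tau_\infty=x_\omega/(1-N_\omega)$.

The map $p\mapsto(p+\tau_\infty N,\tau_\infty)$ takes values in the hyperplane $\{\tau=y\cdot\omega\}$. Lemma 3.3 therefore gives
$$|(I+\tau_\infty S)dp|^2=|dy^\perp|^2+K\,d\psi^2.$$
By (7), our points lie in one level set of $(y^\perp,\psi)$. The right side vanishes almost everywhere on that level set, so again (6) holds only on a null set. ∎

## 11. The limit varifold

We prove Proposition 9.1. Let $V_j$ be the varifold given by Theorem 7.2 for the width $\omega_{n+2}(S^{n+1},\hat g_j)$. We regard it as an integral varifold in the round sphere, with the same multiplicity function.

The measures $\mu_j=w_j\|V_j\|$ have masses tending to $\mathbf L$. Stationarity means that
$$\int\big(w_j\operatorname{div}_{V_j}X+w_j'\,\langle\nabla u,X\rangle\big)\,d\|V_j\|=0\tag{8}$$
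for every vector field $X$. Here $w_j'=dw_j/du\ge0$, and on $\{u<0\}$
$$\frac{w_j'}{w_j}=\frac{j\chi(u)}{u^2}=\frac{\log(1/w_j)}{u^2}.\tag{9}$$
Taking $X=\nabla u$ in (8) gives
$$\int w_j'\,(1-u^2)\,d\|V_j\|=n\int u\,d\mu_j\le C.\tag{10}$$

**11.1. Lemma.** *For every $\varepsilon>0$ and $0<t<1$, we have $\mu_j(\{u\le-\varepsilon\})\to0$ and $\mu_j(\{w_j\le t\})\to0$.*

*Proof.* We may assume $\varepsilon<1/2$. By (9) and (10), $\mu_j(\{-3/4\le u\le-\varepsilon\})\to0$.

Choose a smooth $\zeta\ge0$ that equals $1$ on $[-1,-3/4]$ and $0$ on $[-1/2,1]$. With $X=\zeta(u)\nabla u$, (8) gives
$$n\int\zeta(u)\,|u|\,d\mu_j\le\int|\zeta'(u)|\,d\mu_j\to0.$$
This proves the first assertion.

By (9) and (10) again,
$$\mu_j(\{w_j\le t,\ u>-\varepsilon\})\le C\varepsilon^2/\log(1/t).$$
Since $\varepsilon$ is arbitrary, the second assertion follows from the first. ∎

After passing to a subsequence, the weighted varifolds $w_jV_j$ converge to a varifold $V$ of mass $\mathbf L$ supported in $\overline{S_+}$.

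**11.2. Lemma.** *$V$ is integral, and $\delta V(X)=0$ for every smooth vector field $X$ that is tangent to $\partial S_+$ along $\partial S_+$.*

*Proof.* In the round metric, $V_j$ has generalized mean curvature bounded by $|\nabla w_j|/w_j$. For large $j$ we have $u>-1/2$ on $\{w_j>1/2\}$, so (10) gives
$$\int_{\{w_j>1/2\}}|\nabla w_j|\,d\|V_j\|\le C.$$
Let $V_j^t$ be the restriction of $V_j$ to $\{w_j>t\}$. By slicing [2, 4.10], for almost every $t$ its total first variation is at most
$$\int_{\{w_j>t\}}\frac{|\nabla w_j|}{w_j}\,d\|V_j\|-\frac d{dt}\int_{\{w_j>t\}}|\nabla w_j|\,d\|V_j\|.$$
We can thus choose $t_j\in(1/2,3/4)$ so that the integral varifolds $V_j^{t_j}$ have uniformly bounded mass and first variation.

For $3/4<t<1$, the total variation of $V_j^{t_j}-w_jV_j$ is at most
$$2\mu_j(\{w_j\le t\})+C(1-t).$$
By Lemma 11.1, $V_j^{t_j}\to V$. Allard's compactness theorem [2, 6.4] shows that $V$ is integral.

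If $X$ is tangent to the equator, then $|\langle\nabla u,X\rangle|\le C|u|$. Multiply $X$ by a cutoff with values in $[0,1]$ that equals $1$ on $\{u\ge-\varepsilon/2\}$ and $0$ on $\{u\le-\varepsilon\}$. This does not change $\delta V(X)$. Now (8) and (10) give $|\delta V(X)|\le C\varepsilon$ for every small $\varepsilon$. ∎

Let $\iota$ be the reflection across $\partial S_+$, and set $W=V+\iota_\#V$. This is an integral varifold of mass $2\mathbf L$. For any $X$, the field $X+\iota_*X$ is tangent to the equator, so
$$\delta W(X)=\delta V(X+\iota_*X)=0.$$

Suppose that $n\le3$. The $V_j$ are then smooth closed hypersurfaces with integer multiplicities, so they are cyclic. By a theorem of White [20], a limit of cyclic integral varifolds with locally uniformly bounded first variation is cyclic. Hence $V$ is cyclic in $S_+$.

The mod 2 boundary of $V$ is therefore a flat chain supported in $\partial S_+$. It is fixed by $\iota$, and cancels in $W$. So $W$ is cyclic, and Proposition 9.1 is proved. ∎

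## Appendix A

We quote the following from [16, Theorem 1.1 and Lemma 2.1].

**A.1. Theorem.** *For $n\ge2$, a closed connected minimal hypersurface of $S^{n+1}$ that is not totally geodesic has volume at least $\vartheta_n|S^n|$. The sequence $\vartheta_n$ is strictly decreasing, with $\vartheta_2=\pi/2$ and $\vartheta_4\le3/2$.*

Its extension to varifolds is a dimension reduction, of the kind also used in [16].

**A.2. Theorem.** *Let $W\neq0$ be a stationary integral $n$-varifold in $S^{n+1}$, cyclic if $n\le3$. If its mass is less than $\vartheta_n|S^n|$, then $W$ is an equator with multiplicity one.*

*Proof.* Apply the monotonicity formula to the cone over $W$. It shows that $W$ and all its iterated tangent cones have density less than $\vartheta_n<2$ at every point. They have multiplicity one, and by Allard's theorem any point with a planar tangent cone is regular.

Suppose that $W$ has a singular point. Federer's dimension reduction [18] produces an iterated tangent cone $\mathbb R^{n-d}\times C$, with $1\le d\le n$. Here $C\subset\mathbb R^{d+1}$ is a nonplanar stationary $d$-dimensional cone that is smooth away from the origin.

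- If $d=1$, then $C$ consists of three rays and has density $3/2$. This forces $n\le3$. But then the cone is cyclic by [20], which three half-hyperplanes are not.
- If $d=2$, the link of $C$ is a disjoint union of great circles in $S^2$. It is therefore a single circle, and $C$ is a plane.
- If $d\ge3$, the link is connected because the density is less than $2$. By Theorem A.1, the density is at least $\vartheta_{d-1}>\vartheta_n$.

Each case is impossible, so $W$ is smooth. It is connected because its mass is less than $2|S^n|$, and Theorem A.1 shows that it is an equator. ∎
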